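\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newtheorem{theo}{Theorem}
\newtheorem{lem}{Lemma}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Cliff}{Cliff}

\begin{document}

\title{Existence of $(2r-2)$-secant $(r-2)$-planes on arbitrary curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a linear system of dimension $r\geq 3$ and degree $d\geq 4r-2$ on a smooth projective curve always has a $(2r-2)$-secant $(r-2)$-plane. Nothing is assumed about the curve, its genus or the characteristic, and the bound on the degree is optimal. It follows that a curve of Clifford dimension $r\geq3$ has genus $4r-2$, as conjectured by Eisenbud, Lange, Martens and Schreyer.
\end{abstract}

\maketitle

\section{Introduction}
A count of parameters suggests that a curve in $\mathbb P^r$ meets some linear subspace of codimension two in $2r-2$ points. We determine the degree from which this is true for every curve. The problem is set up in 1.1 and its history is recalled in 1.2. The results are stated in 1.3, and 1.4 outlines the argument.

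\subsection{}
Let $C$ be a smooth connected projective curve of genus $g$ over an algebraically closed field of any characteristic. Line bundles are written additively and $K$ is the canonical bundle. A $g^r_d$ is a pair $(L,V)$, where $\deg L=d$ and $V\subset H^0(L)$ has dimension $r+1$. It may be incomplete and may have base points. For an effective divisor $Z$ we put
\[ V(-Z)=V\cap H^0(L-Z),\qquad \rk_V Z=\dim V-\dim V(-Z). \]
We call $Z$ a \emph{secant divisor} if $\dim V(-Z)\geq 2$. Every effective subdivisor of a secant divisor is secant. When $V$ embeds $C$ in $\mathbb P^r$, a secant divisor of degree $2r-2$ is a subscheme of length $2r-2$ lying in an $(r-2)$-plane. Projection from it gives a $g^1_{d-2r+2}$.

\subsection{}
Castelnuovo \cite{Ca} computed the virtual number of secant divisors of degree $2r-2$; see also \cite{Mac} and \cite[Chapter VIII]{ACGH}. They exist when this number is nonzero. But the number is an alternating sum, and it does vanish in some cases. For general curves, existence theorems were obtained by Farkas \cite{Fa}. For arbitrary complex curves, Coppens and Martens \cite{CM} proved that there is a secant divisor of degree $2r-3$ as soon as $d\geq 4r-7$. The last point cannot always be added. Smooth plane curves have no node, and a smooth intersection of two cubic surfaces has no quadrisecant line.

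The question is tied to the Clifford index. Put $\Cliff L=\deg L-2h^0(L)+2$. The \emph{Clifford index} of $C$ is the minimum of $\Cliff L$ over the bundles with $h^0(L)\geq2$ and $h^1(L)\geq2$. The \emph{Clifford dimension} is the least value of $h^0(L)-1$ among those which reach the minimum. For each $r\geq3$, Eisenbud, Lange, Martens and Schreyer \cite{ELMS} constructed complex curves of Clifford dimension $r$ and genus $4r-2$, whose Clifford index is computed by a half-canonical $g^r_{4r-3}$. Such a system has no secant divisor of degree $2r-2$. They conjectured that every curve of Clifford dimension $r\geq 3$ has these invariants, and checked it for $r\leq 9$. The case $r=3$ is due to Martens \cite{Mar}, and Knutsen \cite{Kn} treated the curves lying on K3 surfaces.

\subsection{}
We show that the examples of \cite{ELMS} have the largest possible degree, among all linear systems.

\begin{theo}\label{main}
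Let $r\geq3$. Every $g^r_d$ with $d\geq 4r-2$ has a secant divisor of degree $2r-2$. More precisely, if $d\geq 4r-4$ and $(L,V)$ is a $g^r_d$ without such a divisor, then
\[ d=4r-3,\qquad g=4r-2,\qquad 2L=K,\qquad V=H^0(L). \]
\end{theo}

Applied to a system which computes the Clifford dimension, this gives the conjectured invariants, in every characteristic.

\begin{theo}\label{clifford}
A curve of Clifford dimension $r\geq 3$ has genus $4r-2$, Clifford index $2r-3$ and gonality $2r$. Every line bundle $L$ with $h^0(L)=r+1$ which computes its Clifford index satisfies $2L=K$.
\end{theo}

\subsection{}
The proof compares two inequalities. In sections \ref{relations} and \ref{signs} we find a three-term recurrence for the Castelnuovo numbers. It shows that they are positive, roughly, as long as $g\leq d^2/(4r-6)$. The classical genus bound is about twice as large, so we need a better one. It holds under the following condition on $(L,V)$:
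\begin{equation}\tag{P}\label{P}
2\rk_V Z\geq \deg Z+1\quad\text{for every effective $Z$ with } 1\leq \deg Z\leq 2r-1.
\end{equation}

\begin{theo}\label{genus}
Let $(L,V)$ be a $g^r_d$ satisfying \eqref{P}, with $r\geq3$, $d\geq 4r-4$ and $g-d+r\geq2$. There is an integer $m\geq2$ such that
\[ g-1\ \leq\ m\Big(d-\frac32\Big)-m^2\Big(r-\frac32\Big). \]
In particular $(4r-6)(g-1)\leq (d-\frac32)^2$.
\end{theo}

We prove this in section \ref{growth}. A secant divisor of degree $2r-3$ forces the multiples of $L$ to have as many sections as they would have on a surface of degree $2r-3$. The first step of this growth is the inequality $h^0(2L)\geq 4r-2$, which is proved in \cite{ELMS} for the systems computing the Clifford dimension. In section \ref{conclusion} we show, by induction on $r$, that a system of degree at least $4r-4$ without secant divisors of degree $2r-2$ satisfies \eqref{P}, and we deduce theorem \ref{main}. Theorem \ref{clifford} is proved in section \ref{applications}.

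\section{Short review of Castelnuovo's formula}

\subsection{}
To a $g^r_d$ we attach the integers
\[ n=r-1,\qquad k=d-2r+2. \]
On the symmetric product $C_{2n}$, the space $V$ maps to the vector bundle with fibre $H^0(L|_Z)$ at $Z$. The secant divisors of degree $2n$ form the locus where this map has rank at most $n$. Its expected dimension is zero. The degree of the corresponding Porteous class is \cite[Theorem 1.2]{ELMS}
\begin{equation}\label{castelnuovo}
B_n(k,g)=\sum_{i=0}^{n}\frac{(-1)^i}{n+1-i}\binom{k+n-i}{n-i}\binom{k+n-1-i}{n-i}\binom gi .
\end{equation}
This degree depends only on $(C,L)$ and is constant in smooth families. As $(C,L)$ lifts to characteristic zero, the formula holds over any algebraically closed field. The Porteous class is supported on the degeneracy locus \cite[Theorem 14.4]{Fu}. Hence \emph{if there is no secant divisor of degree $2n$, then $B_n(k,g)=0$.} We will only use this with $k\geq2$.

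\subsection{}
Let $F(z)={}_2F_1(k,k+1;2;z)$. The coefficient of $z^j$ in $F$ is $\frac1{j+1}\binom{k+j}{j}\binom{k+j-1}{j}$, so \eqref{castelnuovo} reads
\begin{equation}\label{series}
\sum_{j\geq0}B_j(k,g)z^j=(1-z)^gF(z).
\end{equation}
Euler's transformation $F(z)=(1-z)^{1-2k}\,{}_2F_1(2-k,1-k;2;z)$ turns this into
\begin{equation}\label{euler}
\sum_{j\geq0}B_j(k,g)z^j=(1-z)^{g-2k+1}\sum_{j=0}^{k-2}N_jz^j,\qquad N_j=\frac1{j+1}\binom{k-2}{j}\binom{k-1}{j}.
\end{equation}

\section{Relations between Castelnuovo numbers}\label{relations}

\subsection{}
We fix $k$ and $g$ and write $B_j=B_j(k,g)$. Thus $B_0=1$, and we set $B_{-1}=0$.

\begin{theo}\label{recurrence}
For $j\geq0$ and $h=g-k-j$ we have
\[ (j+1)(j+2)B_{j+1}+2(j+1)h\,B_j+h(h+1)B_{j-1}=k(k-1)B_j . \]
\end{theo}

\begin{proof}
Let $\theta=z\,d/dz$. The hypergeometric equation for $F$ is
\[ (1-z)\theta^2F+\big(1-(2k+1)z\big)\theta F-k(k+1)zF=0 . \]
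Put $y=(1-z)^gF$ and $w=z/(1-z)$. Then
\[ (1-z)^g\theta F=\theta y+gwy,\qquad (1-z)^g\theta^2F=\theta^2y+2gw\,\theta y+\big(gw(1+w)+g^2w^2\big)y . \]
We multiply the equation by $(1-z)^{g+1}$ and collect the powers of $z$:
\begin{multline*}
\theta(\theta+1)y+z\Big(2(\theta+1)(g-k-\theta)-k(k-1)\Big)y\\ +z^2(g-k-\theta)(g-k-1-\theta)y=0 .
\end{multline*}
By \eqref{series}, the coefficient of $z^{j+1}$ is the stated relation.
\end{proof}

\subsection{}
The recurrence yields the form of the theorem of Coppens and Martens \cite{CM} that we need. As in their work, an empty secant variety would make too many enumerative classes vanish.

\begin{theo}\label{almost}
Every $g^r_d$ with $r\geq2$ and $g-d+r\geq2$ has a secant divisor of degree $2r-3$.
\end{theo}

\begin{proof}
The system $(L,V)$ is special, so $k\geq 2$ by Clifford's theorem. Suppose that it has no such divisor, and choose $x\in C$. Then $(L+x,V)$ is a $g^r_{d+1}$ without secant divisors of degree $2r-2$. An $r$-dimensional subspace of $V(-x)$ defines on $L-x$ a $g^{r-1}_{d-1}$ without secant divisors of degree $2r-4$. Hence
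\[ B_n(k+1,g)=B_{n-1}(k+1,g)=0 . \]
Apply theorem \ref{recurrence} with $k+1$ in place of $k$, for $j=n-1,\ldots,1$ in turn. For these values $h\geq g-k-n=g-d+r-1\geq1$. We find $B_0(k+1,g)=0$, which is absurd.
\end{proof}

\section{Signs of the Castelnuovo numbers}\label{signs}

\subsection{}
For small genus, formula \eqref{euler} is enough.

\begin{lem}\label{small}
Let $n\geq2$, $k\geq2n$ and $g\leq 2k$. Then $B_n(k,g)=0$ if and only if $k=2n+1$ and $g=2k$.
\end{lem}

\begin{proof}
Since $n\leq k-2$, the numbers $N_0,\ldots,N_n$ are positive. If $g\leq 2k-1$, the series $(1-z)^{g-2k+1}$ has nonnegative coefficients, so $B_n\geq N_n>0$. If $g=2k$, then $B_n=N_n-N_{n-1}$. The ratio
\[ \frac{N_n}{N_{n-1}}=\frac{(k-n)(k-n-1)}{n(n+1)} \]
equals $1$ exactly when $k=2n+1$.
\end{proof}

\subsection{}
For larger genus we use the recurrence.

\begin{theo}\label{positive}
Let $n\geq2$, $k\geq 3n$ and $g>2k$. If $(4n-2)(g-1)\leq(k+2n-\frac32)^2$, then $B_n(k,g)>0$.
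\end{theo}

\begin{proof}
Set $H_i=g-k+1-i$, which is positive for $i\leq n+1$, and
\[ v_i=B_{i-1}\Big/\binom{g-k+1}{i}\qquad(0\leq i\leq n+1). \]
Then $v_0=0$ and $v_1>0$. Theorem \ref{recurrence} becomes
\begin{equation}\label{normal}
v_{i+1}=c_iv_i-v_{i-1},\qquad c_i=\frac{k(k-1)}{iH_i}-2\qquad(1\leq i\leq n).
\end{equation}
We have to show that $v_{n+1}>0$. Put $t=(k-\frac12)^2/(4n-2)$. The last hypothesis says that $g\leq t+k+n$. Thus
\begin{equation}\label{estimates}
H_i\leq t+n+1-i,\qquad k(k-1)=(4n-2)t-\frac14,\qquad t\geq\frac{(3n-\frac12)^2}{4n-2}>\frac{9n}4 .
\end{equation}

Let $i=n-a$ with $2\leq a\leq n-1$. Then
\begin{align*}
k(k-1)-4iH_i&\geq(4a-2)t-\tfrac14-4(n-a)(a+1)\\
&>\big(5a-\tfrac{17}2\big)n+4a(a+1)-\tfrac14>0 .
\end{align*}
So $c_i\geq2$ for $i\leq n-2$, and the sequence $v_0,\ldots,v_{n-1}$ is increasing and convex. As $v_0=0$, we get $v_{n-1}>0$ and $v_{n-2}\leq\frac{n-2}{n-1}v_{n-1}$. By the last two relations \eqref{normal}, it remains to prove that
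\begin{equation}\label{last}
c_n>0\qquad\text{and}\qquad c_n\Big(c_{n-1}-\frac{n-2}{n-1}\Big)>1 .
\end{equation}
By \eqref{estimates} we have
\[ c_{n-1}+2\geq\frac{(4n-2)t-\frac14}{(n-1)(t+2)},\qquad c_n+2\geq\frac{(4n-2)t-\frac14}{n(t+1)}, \]
and both bounds increase with $t$. We distinguish three cases.

\medskip\noindent\underline{First case: $n=2$.} Here $t\geq\frac{121}{24}$. Hence $c_1\geq\frac{382}{169}$ and $c_2\geq\frac{14}{29}$, so $c_1c_2\geq\frac{5348}{4901}>1$.

\medskip\noindent\underline{Second case: $n=3$.} Here $t\geq\frac{289}{40}$. Hence $c_2\geq\frac{702}{369}>\frac{19}{10}$ and $c_3\geq\frac{302}{329}>\frac9{10}$, so $c_3(c_2-\frac12)>1$.

\medskip\noindent\underline{Third case: $n\geq4$.} From $t>9n/4$ we get
\begin{align*}
(4n-2)t-\tfrac14-\tfrac{19}5(n-1)(t+2)&>\tfrac1{20}(9n^2-71n+147)>0,\\
(4n-2)t-\tfrac14-(4n-4)(t+1)&=2t-4n+\tfrac{15}4>0 .
\end{align*}
The quadratic polynomial is positive because its discriminant is negative. Therefore $c_{n-1}>\frac95$ and $c_n>2-\frac4n$. The product in \eqref{last} exceeds
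\[ \frac{(2n-4)(4n+1)}{5n(n-1)}=1+\frac{3n^2-9n-4}{5n(n-1)}>1. \qedhere\]
\end{proof}

\section{Growth of the multiples of a linear system}\label{growth}
In this section $(L,V)$ is a $g^r_d$ satisfying \eqref{P}, with $r\geq3$ and $g-d+r\geq2$. The hypothesis $d\geq4r-4$ is only used from \ref{pencils} on. Condition \eqref{P} implies that $V$ has no base point and no secant divisor of degree $2r-2$.

\subsection{}\label{separation}
We say that a line bundle $N$ \emph{separates} an effective divisor $Z$ if the map $H^0(N)\to H^0(N|_Z)$ is onto.

Call a linear form $\lambda$ on $H^0(N|_Z)$ \emph{primitive} if it does not factor through the restriction to a proper subdivisor of $Z$. The $\mathcal O_Z$-submodules of $H^0(N|_Z)$ are the kernels of the restrictions to subdivisors. So the kernel of a primitive form contains no nonzero submodule. Consequently, for every decomposition $N=N_1+N_2$, the pairing
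\begin{equation}\label{pairing}
H^0(N_1|_Z)\times H^0(N_2|_Z)\ni(x,y)\longmapsto\lambda(xy)
\end{equation}
is perfect. Every nonzero form comes from a primitive form on a nonzero subdivisor.

The first lemma is a version of a well-known criterion for points to impose independent conditions on quadrics; compare \cite{GL} and \cite{ELMS}.

\begin{lem}\label{quadrics}
Let $Z$ be effective of degree at most $2r-1$. The products of two elements of $V$ span $H^0(2L|_Z)$, and $iL$ separates $Z$ for all $i\geq2$.
\end{lem}

\begin{proof}
Otherwise these products are killed by a primitive form on some nonzero $Z'\leq Z$. The image of $V$ in $H^0(L|_{Z'})$ is then isotropic for \eqref{pairing}. So $2\rk_VZ'\leq\deg Z'$, against \eqref{P}. For $i>2$, multiply by powers of an element of $V$ with no zero on $Z$.
\end{proof}

\begin{lem}\label{reduction}
Let $E$ be a line bundle and let $Z$ be an effective divisor of degree at most $2r-1$ which is not separated by $E+L$. There is a divisor $Z'$ with $0<Z'\leq Z$ such that
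\begin{enumerate}
\item[a)] $h^0(E+L)-h^0(E+L-Z')=\deg Z'-1$,
\item[b)] $2\big(h^0(E)-h^0(E-Z')\big)\leq\deg Z'-1$,
\item[c)] $h^0(E-L-Z')=h^0(E-L)$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $Z'\leq Z$ minimal among the subdivisors not separated by $E+L$. All its proper subdivisors are separated. So the image of $H^0(E+L)$ in $H^0((E+L)|_{Z'})$ is the kernel of a primitive form $\lambda$, which gives a).

The images of $V$ and $H^0(E)$ are orthogonal for \eqref{pairing}. The second one therefore has dimension at most $\deg Z'-\rk_VZ'$, and b) follows from \eqref{P}. Finally the image of $H^0(E-L)$ is orthogonal to all products of two elements of $V$. It is zero by lemma \ref{quadrics}, which proves c).
\end{proof}

\subsection{}\label{thepencil}
By theorem \ref{almost} we can fix a secant divisor $D$ of degree $2r-3$. Put $A=L-D$. No divisor $D+x$ is secant, so $V(-D)$ is a base point free pencil of sections of $A$. For every line bundle $E$, the base point free pencil trick \cite[Chapter III]{ACGH} gives
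\begin{equation}\label{trick}
h^0(E+A)\geq 2h^0(E)-h^0(E-A).
\end{equation}
We will study the integer
\[ \varphi(E)=h^0(E+L)-2h^0(E)+h^0(E-A). \]
If $E+L$ separates $D$, then $h^0(E+L)=2r-3+h^0(E+A)$. So by \eqref{trick}
\begin{equation}\label{good}
\varphi(E)\geq2r-3\quad\text{whenever $E+L$ separates $D$.}
\end{equation}
On the other hand, parts a) and b) of lemma \ref{reduction} show that
\begin{equation}\label{monotone}
\varphi(E)\geq\varphi(E-Z')\quad\text{whenever $Z'$ is given by lemma \ref{reduction}.}
\end{equation}

\begin{theo}\label{middle}
If $h^0(E-L)>0$, then $\varphi(E)\geq2r-3$.
\end{theo}

\begin{proof}
We argue by induction on $\deg E$, which is at least $d$. If $E+L$ separates $D$, use \eqref{good}. Otherwise apply lemma \ref{reduction} to $D$. By part c), the bundle $E-Z'$ again satisfies the hypothesis, and \eqref{monotone} concludes.
\end{proof}

\subsection{}\label{pencils}
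From now on $d\geq4r-4$. When $E-L$ has no section we obtain almost the same bound, by also using a secant divisor of $|E|$.

\begin{lem}\label{rankfour}
If $h^0(N)\geq2$, then $h^0(N+L)\geq2r+1$.
\end{lem}

\begin{proof}
Choose a pencil $U=\langle u_1,u_2\rangle\subset H^0(N)$. After subtracting its base divisor from $N$, we may suppose that it has no base point. The kernel of $U\otimes V\to H^0(N+L)$ consists of the tensors $u_1\otimes u_2\sigma-u_2\otimes u_1\sigma$, where $\sigma\in H^0(L-N)$ and $u_1\sigma,u_2\sigma\in V$.

Suppose there are two independent such sections $\sigma$ and $\sigma'$. The pairs $(u_1\sigma,u_2\sigma)$ and $(u_1\sigma,u_1\sigma')$ show that the divisors of $\sigma$ and of $u_1$ are both secant. Their degrees add up to $d$, so one of them has degree at least $2r-2$. This is impossible, hence the kernel has dimension at most one.
\end{proof}

\begin{theo}\label{tail}
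If $h^0(E)\geq2$ and $h^1(E)\geq2$, then $\varphi(E)\geq2r-4$.
\end{theo}

\begin{proof}
We argue by induction on $\deg E$, and write $s=h^0(E)$. Subtracting an effective divisor from $E$ does not decrease $h^1(E)$.

\medskip\noindent\underline{First case: $s=2$.} Lemma \ref{rankfour} gives $\varphi(E)\geq 2r+1-4$.

\medskip\noindent\underline{Second case: $3\leq s\leq r-1$.} By theorem \ref{almost}, the complete system $|E|$ has a secant divisor $Z$ of degree $2s-5$. If $E+L$ separates $Z$, lemma \ref{rankfour} applied to $E-Z$ gives
\[ h^0(E+L)=2s-5+h^0(E-Z+L)\geq2s+2r-4 . \]
Otherwise lemma \ref{reduction} provides $Z'\leq Z$. We have $h^0(E-Z')\geq h^0(E-Z)\geq2$, so the induction hypothesis and \eqref{monotone} apply.

\medskip\noindent\underline{Third case: $s\geq r$.} If $E+L$ separates $D$, use \eqref{good}. Otherwise lemma \ref{reduction} provides $Z'\leq D$. By part b) we have $h^0(E-Z')\geq s-(r-2)\geq2$, and again the induction hypothesis and \eqref{monotone} apply.
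\end{proof}

\subsection{}
We now prove theorem \ref{genus}. Put $a_i=h^0(iL)$ and $b_i=h^1(iL)$, so that $a_i-b_i=id-g+1$. For $i\geq1$ the bundle $(i+1)L$ separates $D$, by lemma \ref{quadrics}. Hence
\[ h^0(K-iL-A)=h^1\big((i+1)L-D\big)=b_{i+1}, \]
and
\[ \delta_i:=a_{i+1}-2a_i+a_{i-1}=b_{i-1}-2b_i+b_{i+1}=\varphi(K-iL). \]
Let $m$ be the smallest positive integer with $b_m\leq1$. Since $b_1\geq g-d+r\geq2$, we have $m\geq2$.

Theorem \ref{middle} gives $\delta_i\geq2r-3$ whenever $b_{i+1}>0$. This covers $1\leq i\leq m-2$, and also $i=m-1$ if $b_m=1$. If $b_m=0$, theorem \ref{tail} applies to $K-(m-1)L$, because $b_{m-1}\geq2$ and $a_{m-1}\geq2$. In both cases $\delta_{m-1}\geq2r-4+b_m$. As $a_0=1$ and $a_1\geq r+1$, we obtain
\[ a_m=a_0+m(a_1-a_0)+\sum_{i=1}^{m-1}(m-i)\delta_i\ \geq\ mr+(2r-3)\binom m2+b_m . \]
Therefore
\[ g-1=md-a_m+b_m\leq m(d-r)-(2r-3)\binom m2=m\Big(d-\frac32\Big)-m^2\Big(r-\frac32\Big). \]
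The last assertion of the theorem follows by maximizing over real $m$. \qed

\section{Linear systems without $(2r-2)$-secant $(r-2)$-planes}\label{conclusion}
We prove theorem \ref{main} by induction on $r\geq3$. Let $(L,V)$ be a $g^r_d$ with $d\geq4r-4$ and without secant divisors of degree $2r-2$. Then $n\geq 2$, $k\geq2n$ and $B_n(k,g)=0$. Lemma \ref{small} gives $g\geq2k$, so
\[ g-d+r\geq d-3r+4\geq r . \]

\subsection{}
Let us check \eqref{P}. Suppose that $1\leq\deg Z\leq2r-1$ and $\deg Z\geq2\rho$, where $\rho=\rk_VZ$.

If $\rho=0$, then $V$ has a base point $x$. By theorem \ref{almost}, the system $(L-x,V)$ has a secant divisor of degree $2r-3$. Adding $x$ to it gives a contradiction.

So $1\leq\rho\leq r-1$. Choose an effective $Y\leq Z$ of degree $2\rho$, and consider $V(-Z)$ as a space of sections of $L-Y$. This is a linear system of dimension $r'=r-\rho$ and degree
\[ d'=d-2\rho\geq4r'+2\rho-4\geq4r'-2 . \]
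It has no secant divisor of degree $2r'-2$, since we could add $Y$ to such a divisor. This is impossible for $r'=1$, where the zero divisor is secant. It is impossible for $r'\geq3$ by the induction hypothesis.

There remains the case $r'=2$. The system then embeds $C$ as a smooth plane curve of degree $d'=k+2$, with hyperplane bundle $H=L-Y$. Thus $h^0(H)=3$ and $K-H=(k-2)H$. A subscheme of the plane of length at most $k-1$ imposes independent conditions on forms of degree $k-2$. Since $\deg Y=2r-4\leq k-2$, the bundle $K-H$ separates $Y$. The Riemann--Roch theorem gives $h^0(L)=h^0(H+Y)=h^0(H)=3$, whereas $h^0(L)\geq r+1\geq4$. This proves \eqref{P}.

\subsection{}
Theorem \ref{genus} now provides an integer $m\geq2$, and its inequality can be rewritten as
\[ g-2k\ \leq\ (m-2)\Big(k-\frac12-m\big(n-\frac12\big)\Big). \]
Suppose that $g>2k$. Then $m\geq3$ and $k-\frac12>3(n-\frac12)$, that is, $k\geq3n$. The last assertion of theorem \ref{genus} is the remaining hypothesis of theorem \ref{positive}. So $B_n(k,g)>0$, a contradiction.

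Hence $g\leq2k$, and lemma \ref{small} gives $k=2n+1$ and $g=2k$. In other words $d=4r-3$ and $g=4r-2$.

\subsection{}
It remains to identify the system. Take $D$ and $A$ as in \ref{thepencil}. By lemmas \ref{quadrics} and \ref{rankfour},
\[ h^0(2L)=2r-3+h^0(A+L)\geq4r-2=g . \]
As $2L$ has degree $2g-2$, this forces $2L=K$ and $h^0(A+L)=2r+1$. Now $K$ separates $D$, so $h^0(D)=1$. Inequality \eqref{trick} with $E=L$ becomes $2r+1\geq2h^0(L)-1$. Thus $V=H^0(L)$, and theorem \ref{main} is proved. \qed

\section{Gonality and Clifford dimension}\label{applications}

\subsection{}
We prove theorem \ref{clifford}. Let $C$ have Clifford index $c$ and Clifford dimension $r\geq3$. Let $L$ compute $c$, with $h^0(L)=r+1$ and degree $d=c+2r$, and put $V=H^0(L)$. The bundle $K-L$ also computes $c$. So $h^1(L)\geq r+1$, that is, $d\leq g-1$. By the definition of $r$,
\begin{equation}\label{minimal}
\Cliff N\geq c+1\quad\text{whenever } 2\leq h^0(N)\leq r\text{ and }h^1(N)\geq2 .
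\end{equation}

The system satisfies \eqref{P}. Indeed, let $Z$ violate it, and put $\rho=\rk_VZ\leq r-1$. Then $h^0(L-Z)=r+1-\rho\geq2$, $h^1(L-Z)\geq 2$ and
\[ \Cliff(L-Z)=c-\deg Z+2\rho\leq c . \]
This contradicts the minimality of $c$ if $\rho=0$, and \eqref{minimal} if $\rho\geq1$. In particular there is no secant divisor of degree $2r-2$, and the results of \ref{separation} and \ref{thepencil} apply. The pencil $A=L-D$ has degree $c+3$.

\subsection{}
To use theorem \ref{main} we need the inequality $d\geq4r-3$. It is proved in \cite{ELMS}; we include an argument valid in every characteristic.

Put $s=h^0(D)$. Then $s\leq r$ because $L$ has no base point, and $h^1(D)\geq h^1(L)\geq2$. Inequality \eqref{trick} gives $h^0(L+A)\geq2r+2-s$.

Suppose that $s\geq2$. By \eqref{minimal} applied to $D$, we have $2s\leq2r-2-c$. Hence $c<2r-2$ and
\[ 2h^0(L+A)\geq2r+6+c . \]
As $L+A$ has degree $2c+2r+3$, it follows that $\Cliff(L+A)\leq c-1$. So $h^1(L+A)\leq1$, and
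\[ h^0(L+A)\leq(d+c+3)-g+2\leq c+4 . \]
Comparing the two bounds on $h^0(L+A)$, we get $c\geq2r-2$, a contradiction.

So $s=1$, and $h^0(2L)=2r-3+h^0(L+A)\geq4r-2$. Clifford's theorem gives $h^0(2L)\leq d+1$, whence $d\geq4r-3$.

\subsection{}
Theorem \ref{main} now shows that $d=4r-3$, $g=4r-2$ and $2L=K$. Thus $c=2r-3$, and $A$ is a pencil of degree $2r$. A line bundle $N$ of smaller degree with $h^0(N)\geq2$ would have $h^1(N)\geq2$. It would contradict \eqref{minimal} if $h^0(N)=2$, and the minimality of $c$ otherwise. So the gonality is $2r$. \qed

\subsection{}
A curve of Clifford dimension $1$ has gonality $c+2$. On a curve of Clifford dimension $2$, a net computing $c$ has no secant divisor of degree $2$, so it is very ample. Hence, in genus at least $4$, the gonality equals $c+2$ except for smooth plane curves and for the curves of theorem \ref{clifford}. Table \ref{tab} lists the first cases of theorems \ref{main} and \ref{clifford}. Over $\mathbb C$ each exceptional pair $(d,g)$ occurs, by \cite{ELMS}.

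\begin{table}[ht]
\centering
\caption{Degree from which the expected secant spaces always exist}\label{tab}
\begin{tabular}{|c||c|c|c|c|}\hline
$r$ & Secant spaces & Always exist for & Last exception $(d,g)$ & Its gonality\\ \hline\hline
$3$ & $4$-secant lines & $d\geq10$ & $(9,10)$ & $6$\\ \hline
$4$ & $6$-secant planes & $d\geq14$ & $(13,14)$ & $8$\\ \hline
$5$ & $8$-secant $3$-planes & $d\geq18$ & $(17,18)$ & $10$\\ \hline
\end{tabular}
\end{table}

\end{document}
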